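\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Uniqueness for Riesz gradient flows in any dimension]{Uniqueness and stability of measure solutions for very singular Riesz gradient flows in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Wasserstein gradient flow of the Riesz energy, also known as the porous medium equation with fractional pressure, $u_t=\dv(u\nabla(-\Delta)^{-s}u)$. On the line it is well posed because the energy is displacement convex. In higher dimensions convexity fails, and uniqueness of weak solutions has been an open problem. We solve this problem in every dimension $d\ge2$ for $0<s\le s_0(d)$. Each probability measure is the initial datum of exactly one weak solution in the energy class. The solution depends H\"older continuously on the datum and on an added viscosity. It follows that the inviscid limit holds with an algebraic rate and that the minimizing movement scheme converges without extracting subsequences. Convexity is replaced by a weighted H\"older estimate for the adjoint of the linearized equation, which requires no information on the free boundary.
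\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{eq}
\left\{
\begin{array}{l}
u_t=\kappa\Delta u+\dv\big(u\,\nabla(-\Delta)^{-s}u\big)\quad\text{in }\R^d\times(0,\infty),\\[1mm]
u(0)=\mu,
\end{array}\right.
\end{equation}
where $\kappa\ge0$, $0<s<1$ and $\mu$ is a probability measure. The equation is the formal gradient flow, for the Wasserstein distance, of $\kappa$ times the entropy plus the interaction energy with repulsive potential $c|x|^{2s-d}$.

For $d=1$, Carrillo, Ferreira and Precioso \cite{CFP} proved existence, uniqueness, continuous dependence and the inviscid limit for the logarithmic potential, and extended their gradient flow theory to all locally integrable negative powers. Their proof uses the monotonicity of optimal maps on the line, which makes the energy displacement convex. For $d\ge2$ the Hessian of the potential has negative eigenvalues that are unbounded near the origin, and the theory of \cite{AGS} does not apply.

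Our purpose is to obtain such a theory in higher dimensions. We show that for each $d\ge2$ there is $s_0(d)>0$ such that, for $0<s\le s_0(d)$, problem \eqref{eq} has \emph{exactly one} weak solution for \emph{every} probability measure $\mu$. No entropy condition or selection by an approximation scheme is imposed. The solution is a H\"older continuous function of $(\mu,\kappa)$, up to and including $\kappa=0$. The precise statement is Theorem \ref{main}. Our range of $s$ corresponds to the most singular locally integrable potentials. We do not reach all $s\in(0,1)$, and $s_0(d)$ comes from a compactness argument, so it is not explicit.

The rest of the introduction reviews earlier work, fixes the notion of solution and describes the method. Section 2 contains the a priori estimates for smooth solutions, the central one being Proposition \ref{dual}. The main theorems are stated and proved in Section 3.

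\subsection{Motivation: dislocations, vortices and porous media}

With $d=1$ and $s=1/2$, equation \eqref{eq} describes a density of dislocations, and it also serves as a model for the quasi-geostrophic equation. Besides \cite{CFP}, the one dimensional theory includes uniqueness through viscosity solutions of the integrated equation \cite{BKM} and exponential convergence in self-similar variables \cite{CHSV}. The endpoint $s=0$ is the porous medium equation \cite{Vbook}. The endpoint $s=1$ is the mean field equation for vortices in a superconductor, for which bounded solutions are unique because their velocity is log-Lipschitz \cite{LZ,SV}.

For $d\ge2$ and $0<s<1$, weak solutions were constructed by Caffarelli and V\'azquez \cite{CV1} and by Biler, Imbert and Karch \cite{BIK}, and for measure data by Serfaty and V\'azquez \cite{SV}. Boundedness and H\"older continuity are studied in \cite{CSV}, and self-similar behavior in \cite{CV2}. Lisini, Mainini and Segatti \cite{LMS} obtained solutions as limits of subsequences of the minimizing movement scheme.

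Uniqueness in several dimensions has remained open; see \cite{Vsurvey} and \cite[Section 2.3]{Due}. The results known to us require at least one of the solutions to be regular. Smooth solutions exist and are unique for a short time \cite{ZXC,CJ}. Weak-strong uniqueness holds when one velocity field is Lipschitz \cite{Due,Ser}. Recently Jiang, Qiao, Wu and Zhang \cite{JQWZ} proved uniqueness in $L^\infty_tB^{2-2s}_{\infty,\infty}$, where the velocity is log-Lipschitz. These classes exclude the basic solution with a moving free boundary, the self-similar solution of \cite{BIK,CV2},
\begin{equation}\label{bar}
\mathcal B(x,t)=t^{-d/n}\big(a_*-c_*|x|^2t^{-2/n}\big)_+^{1-s},\qquad n=d+2-2s,
\end{equation}
whose velocity field is only $C^{s}$.

\subsection{Weak solutions and duality}

From now on $d\ge2$, $0<s\le1/8$, and
\[
\alpha=2-2s,\qquad n=d+\alpha,\qquad K=(-\Delta)^{-s},\qquad \LL=(-\Delta)^{1-s}.
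\]
The kernel of $K$ is $C_{d,s}|x|^{2s-d}$, with $C_{d,s}|\mathbb S^{d-1}|=2s(1+O(s))$. Setting $c_s=(d-2s)C_{d,s}$, we have, as principal values,
\[
\nabla Kf(x)=c_s\int\frac{y-x}{|y-x|^{n}}f(y)\,dy,\qquad
\LL f(x)=\alpha c_s\int\frac{f(x)-f(y)}{|y-x|^{n}}\,dy .
\]

\begin{definition}\label{weak}
A weak solution of \eqref{eq} is a narrowly continuous curve of probability measures $u(t)$, $t\ge0$, with $u(0)=\mu$, which belongs to $L^2_{\rm loc}((0,\infty);H^{1-s}(\R^d))$ and satisfies the equation in distributions.
\end{definition}

The quantity $I(u)=\|u\|_{\dot H^{1-s}}^2$ is the dissipation of $\int u\log u$, so this is the usual energy class. For a signed measure $q$ we put
\begin{align*}
\|q\|_{BL}&=\sup\Big\{\int\phi\,dq:\ |\phi|\le1,\ |\nabla\phi|\le1\Big\},\\
\|q\|_{-\gamma}&=\sup\Big\{\int\phi\,dq:\ \phi\text{ bounded},\ |\phi(x)-\phi(y)|\le|x-y|^\gamma\Big\}.
\end{align*}
The distance $W_1(\mu,\nu)=\|\mu-\nu\|_{-1}$ is allowed to be infinite. Jensen's inequality gives $\|\mu-\nu\|_{-\gamma}\le W_1(\mu,\nu)^\gamma$ for $0<\gamma\le1$.

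Stability will follow from a modulus of continuity for solutions of the adjoint linearized equation. At $s=0$ this equation is $\phi_t+(u+\kappa)\Delta\phi=0$, and its maximum principle is dual to the $L^1$ contraction property \cite{Vbook}. For $s>0$ the maximum principle is lost. The error is small at each scale, but infinitely many scales contribute, and together they can produce a strain that is not small.

We absorb these errors by measuring $|\phi(x)-\phi(y)|$ against $|x-y|^\gamma\Theta^{-\eps}$, where $\Theta$ is the rate at which the solution evolves near $x$ at the scale $|x-y|$, and $\gamma\ll\eps\ll1$. Over a few units of the time $1/\Theta$, either the rate grows and the weight improves, or the density fills the ball and the oscillation of $\phi$ decreases by the Krylov--Safonov theorem \cite{KS}.

Several ingredients are borrowed. The blow-up argument is modeled on Simon's proof of the Schauder estimates \cite{Sim}. Compactness comes from a nonlocal form of the Aronson--B\'enilan inequality \cite{AB}. To pass from smooth to weak solutions we combine the commutator estimate of Constantin, E and Titi \cite{CET} with an error formula of the kind used for conservation laws \cite{Bre}.

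\section{Properties of the smooth flow}

Let $\XX$ be the set of nonnegative functions in $L^1\cap H^\infty(\R^d)$. Constants denoted by $c_d,C_d$ depend only on $d$. We fix a smooth radial function $\zeta$ with $1_{B_1}\le\zeta\le1_{B_2}$.

\subsection{The viscous problem and an Aronson--B\'enilan inequality}

\begin{lem}\label{smooth}
For $\kappa>0$, equation \eqref{eq} defines a global mass preserving flow $S^\kappa_t$ on $\XX$. For large $k$, the map $(t,g)\mapsto S_t^\kappa g$ is $C^1$ from $[0,T]\times H^{k+2}$ to $H^k$ near each $g\in\XX$. If $u(t)=S_t^\kappa g$ and $\phi(T)\in H^\infty$, the adjoint equation
\begin{equation}\label{adj}
\phi_t+\kappa\Delta\phi-\nabla Ku\cdot\nabla\phi+K\dv(u\nabla\phi)=0
\end{equation}
has a solution in $C([0,T];H^\infty)$, and $\int\phi(T)\,dS^\kappa_T(g)q=\int\phi(0)\,q$ for all $q\in H^\infty$.
\end{lem}

\begin{proof}
The nonlinearity is a bounded quadratic map from $H^{k+\alpha}$ to $H^k$, and $\alpha<2$. Duhamel's formula therefore gives local existence, smooth dependence on the data, and solvability of the linearized equation and of its adjoint \eqref{adj}. The drift is smooth and bounded, so sign and mass are preserved. Since $\LL u\ge0$ at a maximum point, $\|u\|_\infty$ does not increase. The paraproduct decomposition gives
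$\|u\nabla Ku\|_{H^k}\le C\|u\|_\infty\|u\|_{H^{k+1-2s}}$,
because $\nabla K$ has positive order $1-2s$. By interpolation, the $H^k$ energy estimate is then linear in $\|u\|_{H^k}^2$, and the solution is global.
\end{proof}

The next inequality will be used twice.

\begin{lem}\label{mellin}
Let $s$ be small, depending on $d$. If $w\in H^1\cap L^1\cap L^\infty$ is smooth near the origin, $w(0)=0$ and $\nabla w(0)=0$, then
\[
\int w(y)\,\frac{y\cdot(\nabla Kw(y)-\nabla Kw(0))}{|y|^{n+2}}\,dy\ \ge\ c_d\,s\Big(\int\frac{w(y)}{|y|^{n}}\,dy\Big)^2 .
\]
\end{lem}

\begin{proof}
Consider the integral operator $w\mapsto Kw-Kw(0)-y\cdot\nabla Kw(0)$. Let $\mathsf Y$ be a spherical harmonic of degree $\ell$. For $1-2s<\operatorname{Re}\nu<\alpha$, the operator converges absolutely on $|y|^\nu\mathsf Y$ and gives $k_\ell(\nu)|y|^{\nu+2s}\mathsf Y$, where
\[
k_\ell(\nu)=4^{-s}\,\frac{\Gamma(\frac{\ell-\nu}2-s)\,\Gamma(\frac{\ell+d+\nu}2)}{\Gamma(\frac{\ell-\nu}2)\,\Gamma(\frac{\ell+d+\nu}2+s)} .
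\]
Indeed, to the left of the pole $\nu=\ell-2s$ this is the classical formula for $K$, which follows from the Fourier transform of $|y|^\nu\mathsf Y$ \cite[Chapter IV]{SW}. The Taylor term is present only for $\ell=0,1$, and subtracting it continues the formula across that pole.

Expand $w$ in a real orthonormal basis of spherical harmonics. For a coefficient $W(r)$ of degree $\ell$, put $\widehat W(\nu)=\int_0^\infty r^{-\nu-1}W(r)\,dr$. This function is holomorphic near the line $\operatorname{Re}\nu=\alpha$, and $\nu\widehat W(\nu)$, restricted to nearby vertical lines, varies continuously in $L^2$. Let $\Lambda_\ell(\nu)=(\nu+2s)k_\ell(\nu)$. By Parseval's formula, the contribution of $W$ to the left side is
\[
\frac1{2\pi}\int_{\operatorname{Re}\nu=\alpha-\delta}\Lambda_\ell(\nu)\widehat W(\nu)\widehat W(2\alpha-\nu)\,d\operatorname{Im}\nu
\]
for small $\delta>0$. On the line $\operatorname{Re}\nu=\alpha$, the function $\Lambda_\ell$ is singular only if $\ell\in\{0,2\}$. Its polar part is then $a_\ell/(\alpha-\nu)$, with $a_2>0$ and $a_0\ge c_ds$. Set $a_\ell=0$ for the other degrees. As $\delta\to0$, the contribution becomes
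\[
\frac{a_\ell}2\,\widehat W(\alpha)^2+\frac1{2\pi}\int_{\operatorname{Re}\nu=\alpha}\operatorname{Re}\Lambda_\ell(\nu)\,|\widehat W(\nu)|^2\,d\operatorname{Im}\nu .
\]
For $\ell=0$ the first term is the asserted lower bound. It remains to show that $\operatorname{Re}\Lambda_\ell(\alpha+2it)\ge0$ for $t>0$.

Write $\Psi(x)=\operatorname{Im}(\Gamma'/\Gamma)(x+it)=\sum_{j\ge0}t/((x+j)^2+t^2)$. An argument of $\Lambda_\ell(\alpha+2it)$ is
\[
\vartheta=\arctan t+\int_0^s\Big[\Psi\big(\tfrac\ell2-1+\sigma\big)-\Psi\big(\tfrac{\ell+d}2+1-\sigma\big)\Big]d\sigma .
\]
If $t\ge1$, then $|\Psi'|\le C/t$, so $|\vartheta-\arctan t|\le C_ds/t$. Since $\arctan t\le\frac\pi2-\frac\pi{4t}$, we get $|\vartheta|\le\pi/2$ for small $s$.

If $t\le1$, the series are $O(t)$, except for the term $t/(\sigma^2+t^2)$ that occurs when $\ell\in\{0,2\}$. Its integral is $\frac\pi2-\arctan(t/s)$. Hence
\[
-Cst\le\vartheta\le\tfrac\pi2+\arctan t-\arctan(t/s)+Cst .
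\]
As $\arctan(t/s)\ge\arctan t+t/5$, again $|\vartheta|\le\pi/2$ for small $s$.
\end{proof}

From now on $s$ is small enough for Lemma \ref{mellin}.

\begin{proposition}\label{ab}
Let $\kappa>0$, $g\in\XX$ and $t_0\ge0$. If $t_0>0$, assume that $\LL g\le d/(nt_0)$. Then
\[
\LL S_t^\kappa g\le\frac{d}{n(t+t_0)}\qquad\text{for all }t>0 .
\]
\end{proposition}

\begin{proof}
Let $F_0(y)=|y|^{-n}$. For a locally integrable vector field $J$ that is smooth near the origin and integrable against $|y|^{-n-1}$ at infinity, set $\TT(J)=-\LL\dv J(0)$. Then
\begin{equation}\label{T}
\TT(J)=-\alpha c_s\int J\cdot\nabla F_0\,dy\qquad\text{if }J=O(|y|^3)\text{ at the origin}.
\end{equation}
We claim that if $u\in\XX$ and $\LL u$ attains a maximum $m>0$ at the origin, then
\begin{equation}\label{claim}
\TT(u\nabla Ku)\ge\frac nd\,m^2 .
\end{equation}
The viscous term has the right sign at a maximum. So \eqref{claim} gives $\dot m\le-\frac ndm^2$ for $m(t)=\max\LL S_t^\kappa g$, which proves the proposition.

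Since $m>0$, we have $u(0)>0$. Put $\beta=1-s$. By \cite{Get}, $\LL(R^2-|y|^2)_+^\beta$ equals, in $B_R$, a positive constant independent of $R$. We can therefore choose $A(y)=c(R^2-|y-y_0|^2)$, with $c>0$, so that $U=A_+^\beta$ satisfies
\[
U(0)=u(0),\qquad\nabla U(0)=\nabla u(0),\qquad\LL U=m\ \text{ in }\Omega:=B_R(y_0)\ni0 .
\]
Let $w=u-U$. Both $w$ and $\LL w$ vanish at the origin together with their gradients, and $\LL w\le0$ in $\Omega$. We split $\TT(u\nabla Ku)$ into three terms.

\emph{The term $\TT(u\nabla KU)$.} The function $KU$ is $C^1$ and radial about $y_0$. Its Laplacian is $-m$ in $\Omega$ and is nonnegative outside. Thus $\nabla KU=(f_0-\frac md)(y-y_0)$, where $f_0\ge0$ vanishes in $\Omega$. By homogeneity,
\[
\LL\dv\big((y-y_0)u\big)=n\LL u+(y-y_0)\cdot\nabla\LL u ,
\]
so the affine part contributes $\frac ndm^2$. The part containing $f_0$ is nonnegative by \eqref{T}, because $y\cdot(y-y_0)>0$ outside $\Omega$.

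\emph{The term $\TT(w\nabla Kw)$.} Since $\nabla\LL w(0)=0$, we may subtract the constant $\nabla Kw(0)$ from $\nabla Kw$. The result is nonnegative by \eqref{T} and Lemma \ref{mellin}.

\emph{The term $\TT(U\nabla Kw)$.} In $\Omega$, the function $Kw$ is smooth up to the boundary and subharmonic. Its Taylor polynomial $P$ of order three at the origin is harmonic. Hence $\dv(U\nabla P)$ is a multiple of $A^{\beta-1}1_\Omega$ times the harmonic polynomial $(y-y_0)\cdot\nabla P$. Such a function is annihilated by $\LL$ in $\Omega$, because the Martin kernel of $\LL$ in a ball is a multiple of $A^{\beta-1}$ times the classical Poisson kernel \cite{Bog}. So $\TT(U\nabla P)=0$.

Let $f=Kw-P=O(|y|^4)$. We shall construct $G\ge0$ in $C^1(\overline\Omega\setminus\{0\})$ with
\[
\Delta G=\dv(U\nabla F_0)\ \text{ in }\Omega\setminus\{0\},\qquad G=|\nabla G|=0\ \text{ on }\partial\Omega,
\]
and $|G|+|y||\nabla G|\le C|y|^{-n}$. Two integrations by parts in \eqref{T}, with boundary terms $O(\delta^{2s})$ on $\partial B_\delta$, then give
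\[
\TT(U\nabla f)=\alpha c_s\int_\Omega G\,\Delta f\ge0,
\]
which completes the proof of \eqref{claim}.

After multiplying by a constant, $A=1+2\xi\cdot y-c|y|^2$. Use the variables
\[
x=\frac y{|y|^2}+\xi,\qquad r=|x|,\qquad r_0^2=|\xi|^2+c,\qquad z=r^2-r_0^2=\frac{A}{|y|^2}.
\]
Since $y\cdot\nabla A=2A-2-2\xi\cdot y$, we find
\begin{align*}
\dv(U\nabla F_0)&=2n|y|^{-n-2}\big[A^\beta+\beta A^{\beta-1}(1+\xi\cdot y)\big]\\
&=2n|y|^{-d-2}\big[z^\beta+\beta z^{\beta-1}(r^2-\xi\cdot x)\big].
\end{align*}
Let $\Delta_k=\partial_r^2+\frac{k-1}r\partial_r$. By the Kelvin transform we can take
$G=2n|y|^{2-d}\big(H_0(r)-H_1(r)\,\xi\cdot x\big)$, where
\[
\Delta_dH_0=z^\beta+\beta r^2z^{\beta-1},\qquad \Delta_{d+2}H_1=\beta z^{\beta-1}\qquad(r>r_0),
\]
with zero Cauchy data at $r_0$. The growth bounds follow by integration. Moreover,
\[
0\le H_1(r)=\frac\beta d\int_{r_0}^r(t^2-r_0^2)^{\beta-1}\Big(1-\frac{t^d}{r^d}\Big)t\,dt\le\frac{z^\beta}{2d}.
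\]
Consequently
\[
\Delta_d(H_0-r_0rH_1)=z^\beta+\beta z^{\beta-1}r(r-r_0)-(d-1)\frac{r_0}rH_1\ge0 .
\]
Thus $H_0\ge r_0rH_1$, and $G\ge0$ because $|\xi|<r_0$.
\end{proof}

\subsection{The local limit}

For small $s$, the pressure gradient is close to $\nabla u$ plus an affine field created by distant mass. To state this, define for $u\in\XX$ and $R\ge1$
\begin{gather*}
E[u]=\nabla Ku-\nabla K\big((1-\zeta)u\big)(0),\\
D_R[u]=c_s\int_{|z|>R}\Big(n\frac{z\otimes z}{|z|^2}-{\rm Id}\Big)\frac{u(z)}{|z|^n}\,dz .
\end{gather*}
The matrix $D_R[u]$ is symmetric and has nonnegative trace.

\begin{lem}\label{static}
Let $N\ge1$, and let $u\in\XX$ satisfy
\begin{equation}\label{hyp}
u(y)\le N(1+|y|)^\alpha,\qquad\LL u\le N,\qquad s\int_{|y|>1}\frac{u(y)}{|y|^n}\,dy\le2 .
\end{equation}
Then the following hold for all $R\ge1$, with $C=C(d,N)$.
\begin{enumerate}
\item[i)] $\fint_{B_R}|\LL u|\le C$, $\fint_{B_R}|\nabla u|\le CR^{\alpha-1}$, and for $|z|\le2R$,
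\[
\fint_{B_R}|\nabla u(y-z)-\nabla u(y)|\,dy\le C|z|^{1/2}R^{\alpha-3/2}.
\]
\item[ii)] $\fint_{B_R}\big|E[u]-R^{2s}\nabla u-D_R[u]y\big|\,dy\le CsR$.
\item[iii)] $u(y)\le C_d\fint_{B_{4\delta}(y)}u+C(s+\delta^\alpha)$ for $|y|\le1$ and $0<\delta\le1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Part i):} Let $\zeta_R=\zeta(\cdot/R)$. We have $|\LL\zeta_R|\le C_dR^{-\alpha}$ in $B_{4R}$ and $|\LL\zeta_R|\le C_dsR^d|y|^{-n}$ outside. Testing the nonnegative function $N-\LL u$ with $\zeta_R$ gives the first bound.

Take a Littlewood--Paley decomposition $u=u_{\rm low}+\sum_ru_r$, where $u_r$ has frequencies of order $1/r$ and $r=R/2,R/4,\dots$. Then $\nabla^ju_r$ is $r^{\alpha-j}$ times the convolution of $\LL u$ with an $L^1$-normalized Schwartz kernel of width $r$, uniformly in $s$. The first bound holds on all balls larger than $B_R$, so $\fint_{B_{3R}}|\nabla^ju_r|\le Cr^{\alpha-j}$ for $j=1,2$. The growth of $u$ gives $|\nabla^ju_{\rm low}|\le CR^{\alpha-j}$ on $B_{3R}$. We sum over $r$, using $\min(1,|z|/r)\le(|z|/r)^{1/2}$ and $\alpha\ge7/4$.

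\emph{Part ii):} Split the kernel of $K$ with the factors $\zeta_R$ and $1-\zeta_R$. The first piece has mass $R^{2s}(1+O(s))$, and its moment of order $1/2$ is $O(sR^{2s+1/2})$. By i), its contribution to $\nabla Ku$ is $R^{2s}\nabla u+O(sR)$ in mean over $B_R$.

For the second piece, let $|y|\le R$. The mass in $B_{4R}$ contributes $O(sR)$. For $|z|>4R$ we expand
\[
\frac{z-y}{|z-y|^n}=\frac z{|z|^n}+\Big(n\frac{z\otimes z}{|z|^2}-{\rm Id}\Big)\frac y{|z|^n}+O\big(R^2|z|^{-n-1}\big).
\]
After integration against $c_su(z)$, the first two terms give $\nabla K((1-\zeta)u)(0)$ and $D_R[u]y$ up to $O(sR)$. The last gives $O(sR)$.

\emph{Part iii):} The Poisson formula for $\LL$ in a ball \cite{Lan,Get} gives
\[
u(y)\le C_d\,s\int_{|z|>r}\frac{r^\alpha\,u(y+z)}{(|z|^2-r^2)^{1-s}|z|^d}\,dz+C_dNr^\alpha .
\]
Average over $r\in(\delta,2\delta)$. The resulting kernel is at most $C_d\delta^{-d}$ for $|z|\le4\delta$, and at most $C_ds\delta^\alpha|z|^{-n}$ for $|z|>4\delta$. Now use \eqref{hyp}.
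\end{proof}

The limits of our rescaled solutions will be of the following kind. Here $\eta\in(0,1)$ and $N\ge1$ are fixed.

\begin{definition}\label{state}
A limit state on $[0,h]$ consists of a number $\kappa\in[0,1]$, a bounded measurable symmetric matrix $D(t)$ with $\tr D\ge0$, and a function $u\in C([0,h];L^1_{\rm loc})$ with $0\le u\le N(1+|y|)^2$. We require that $a=u+\kappa$ satisfy, in distributions,
\[
a_t=\tfrac12\Delta a^2+\dv(uDy),\qquad\Delta a\ge-g(t),\qquad g(t):=\frac1{\eta+t}+\tr D(t).
\]
\end{definition}

The lower bound on $\Delta a$ implies $a\in L^\infty_tH^1_{\rm loc}$ and, on every ball,
\begin{equation}\label{cacc}
\int_{B_r}|\Delta a|+\frac1r\int_{B_r}|\nabla a|\le C_dr^d\Big(r^{-2}\sup_{B_{2r}}a+g\Big).
\end{equation}
So the equation $\phi_t+a\Delta\phi-Dy\cdot\nabla\phi=0$ makes sense for continuous $\phi$ in the form
\begin{equation}\label{limadj}
\frac d{dt}\int\phi\chi=-\int\phi\,\big[\Delta(a\chi)+\dv(\chi Dy)\big],\qquad\chi\in C_c^\infty(\R^d).
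\end{equation}
Define $M(t)$ by $\dot M=-DM$ and $M(0)={\rm Id}$, and put
\[
v(y,t)=e^{\int_0^tg}\,a(M(t)y,t),\qquad\lambda(t)=e^{-\int_0^tg}\,\|M(t)\|^{-2}.
\]

\begin{lem}\label{limit}
Consider a limit state and a solution $\phi\in C(\R^d\times[0,h])$ of \eqref{limadj} with $|\phi|\le C(1+|y|)$.
\begin{enumerate}
\item[i)] The function $a$ is continuous for $0<t<h$. For $0\le t'<t\le h$ and almost all $y,y'$,
\begin{equation}\label{hopf}
v(y,t)\ge v(y',t')-\frac{|y-y'|^2}{4\int_{t'}^t\lambda}.
\end{equation}
\item[ii)] Given $(x,t')$, $\delta>0$ and a Brownian motion $W$, there is a process on $[t',h]$ with
\[
dX_t=-DX_t\,dt+\sqrt{2\hat a_t}\,dW_t,\qquad X_{t'}=x,
\]
where $\hat a_t=0$ for $t\le t'+\delta$ and $0\le\hat a_t\le a(X_t,t)$ afterwards, such that
\[
\E\,\phi(X_\sigma,\sigma)=\phi(x,t')+o(1)\qquad\text{as }\delta\to0,
\]
uniformly over stopping times $\sigma\in[t',h]$.
\end{enumerate}
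\end{lem}

\begin{proof}
A tilde denotes composition with $y\mapsto M(t)y$. Let $\Sigma=M^{-1}M^{-T}$, which is Lipschitz in $t$ and uniformly elliptic.

\emph{Part i):} The function $\bar u=\tilde u\det M$ is a locally bounded weak solution of
\[
\bar u_t=\dv\big((\kappa+\bar u/\det M)\Sigma\nabla\bar u\big).
\]
It is locally H\"older continuous, by \cite{LSU} if $\kappa>0$, and by the theory of equations of porous medium type \cite{DGV} if $\kappa=0$. Since $a\Delta a\ge-ga$ and $u\tr D\ge0$, we have
\begin{equation}\label{hj}
a_t-Dy\cdot\nabla a\ge|\nabla a|^2-ga .
\end{equation}
Hence $v_t\ge\lambda|\nabla v|^2$. By convexity this inequality survives mollification in $y$. Integrating along the segment from $y'$ to $y$, traveled with speed proportional to $\lambda$, we obtain \eqref{hopf}.

\emph{Part ii):} In the open set $\{\tilde a>0\}$, interior parabolic regularity shows that $\tilde a$ and $\tilde\phi$ are smooth in $y$ and $C^1$ in $t$, with $\tilde\phi_t+\tilde a\,\Sigma:\nabla^2\tilde\phi=0$. Start the diffusion with $\hat a_t=a(X_t,t)$ at a point where $a>0$. Its coefficients grow at most linearly, so $\sup_t|X_t|$ has moments of all orders. By \eqref{hj},
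\[
(\partial_t-Dy\cdot\nabla+a\Delta)\log a\ge-2g .
\]
It\^o's formula shows that the probability of reaching $\{a=\delta'\}$ is $O(1/|\log\delta'|)$ as $\delta'\to0$. So the diffusion stays in $\{a>0\}$, and $\phi(X_t,t)$ is a martingale.

Next suppose that $\tilde a(y_1,t_1)=0$ with $0<t_1<h$. By \eqref{hopf}, $\tilde a(y,t)\le C|y-y_1|^2/(t_1-t)$ for $t<t_1$. Let $\chi_r$ be an approximate identity centered at $y_1$. By \eqref{cacc}, the measures $\Sigma:\nabla^2(\tilde a\chi_r)$ have bounded total variation as $r\to0$, locally uniformly in $t<t_1$. They have zero mass and concentrate at $y_1$. Since $\phi$ is continuous, \eqref{limadj} shows that $\tilde\phi(y_1,\cdot)$ is constant on $[0,t_1]$.

Now let $y_1=M(t')^{-1}x$. Let $t_1$ be the infimum of the times $t\in(t',h)$ with $\tilde a(y_1,t)>0$, or $t_1=h$ if there are none. Put $X_t=M(t)y_1$ up to time $\min(t_1+\delta,h)$. During this interval $\phi(X_t,t)$ changes by $o(1)$. If $t_1+\delta<h$, then $\tilde a(y_1,t_1+\delta)>0$ by \eqref{hopf}, and we continue with the diffusion above.
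\end{proof}

\subsection{A H\"older estimate for the adjoint equation}

Fix a smooth positive function on $\R^d$ that equals $|y|$ for $|y|\ge1$, and let $F$ be its power of exponent $-n$. For a smooth solution $u$, define the rate $\Theta=\kappa r^{-2}+\rho+\tau$, where
\[
\rho(x,r,t)=\sup_z\frac{u(z,t)}{(r+|z-x|)^\alpha},\qquad
\tau(x,r,t)=\frac s{r^{n}}\int F\Big(\frac{z-x}r\Big)u(z,t)\,dz .
\]
Equations \eqref{eq} and \eqref{adj} are invariant under
\begin{equation}\label{scal}
u\to\ell R^{-\alpha}u(Rx,\ell t),\qquad\phi\to\phi(Rx,\ell t),\qquad\kappa\to\ell R^{-2}\kappa,
\end{equation}
and so are the products $t\Theta$ and $t\LL u$.

\begin{proposition}\label{dual}
There is $C_1=C_1(d)\ge1$ with the following property. For each $\eta\in(0,1)$ there are $0<\gamma\le\eps\le\frac1{2(d+3)}$, $s_1>0$ and $C<\infty$ such that, if we set $b=2C_1\eta\gamma$ and
\[
[\phi]_t=\sup_{x\ne y}\ \frac{|\phi(x,t)-\phi(y,t)|}{|x-y|^\gamma}\ t^b\,\max\big\{\eta,\ t\,\Theta(x,|x-y|,t)\big\}^{\eps},
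\]
then
\[
\sup_{t_0\le t\le T}[\phi]_t\le C\,[\phi]_T .
\]
This holds for all $s\le s_1$, $\kappa>0$ and $0<t_0<T$, all solutions $u$ on $[t_0,T]$ as in Lemma \ref{smooth} with $\LL u\le1/t$, and all solutions $\phi\in C([t_0,T];H^\infty)$ of \eqref{adj}.
\end{proposition}

\begin{proof}
We use constants $L_0$, $L$, $N$, $\eps$, $\gamma$. They are chosen in this order and depend only on $d$ and $\eta$. The conditions on them appear in Steps 4 and 5. We always take $L\ge2(L_0+1)$ and $N>1/\eta$. We write $Q=Q(x,y)=1+2|x|+|y|$.

\emph{Step 1: Normalization.} The supremum of $[\phi]_t$ is finite, because $\phi$ is bounded and Lipschitz, $\Theta\le C(1+r^{-2})$, and $\gamma+2\eps\le1$. If the proposition is false, there are $s_k\to0$ and solutions $u_k,\phi_k$ with $[\phi_k]_{T_k}/\sup_t[\phi_k]_t\to0$. Choose $(x_k,y_k,t_k)$ at which the supremum is attained up to a factor tending to one. After a rigid motion and \eqref{scal}, we have $x_k=0$, $y_k=e_1$ and
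\[
\max\{\eta/t_k,\ \Theta_k(0,1,t_k)\}=1 .
\]
We move the origin of time to $t_k$ and multiply $\phi_k$ by a constant. Then $\phi_k(0,0)-\phi_k(e_1,0)\to1$, $\LL u_k\le1/(\eta+t)$, and for $t\ge0$,
\begin{equation}\label{mod}
|\phi_k(x,t)-\phi_k(y,t)|\le\frac{(1+t/t_k)^{-b}\,|x-y|^\gamma}{\max\{\eta/t_k,\ \Theta_k(x,|x-y|,t)\}^{\eps}} .
\end{equation}
At the terminal time, \eqref{mod} holds with an extra factor $o(1)$. We pass to subsequences freely. One of two alternatives holds for all $k$:
\[
\text{(I)}\quad t_k=\eta,\qquad\qquad\text{(II)}\quad\Theta_k(0,1,0)=1 .
\]

Finally, we use the frame whose origin $\xi_k(t)$ solves
\[
\dot\xi_k=-c_{s_k}\int(1-\zeta(z))\frac z{|z|^{n}}\,u_k(\xi_k+z,t)\,dz,\qquad\xi_k(0)=0 .
\]
This replaces $\nabla Ku_k$ by $E_k=E[u_k]$ in both \eqref{eq} and \eqref{adj}. It does not change \eqref{mod}.

Write $\rho_k(t)=\rho_k(0,1,t)$ and $\tau_k(t)=\tau_k(0,1,t)$. Note that $\kappa_k$, $\rho_k(0)$ and $\tau_k(0)$ are at most $1$. Let $h_k$ be the first time at which one of the following happens:
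\begin{enumerate}
\item[(a)] $\rho_k(t)=N$;
\item[(b)] $\tau_k(t)=2$;
\item[(c)] $t$ is the terminal time;
\item[(d)] $t=\eta$, in alternative (I);
\item[(e)] $t=L$, in alternative (II).
\end{enumerate}
We may assume that the same case occurs for all $k$, that $h_k\to h\in[0,L]$, and that $\kappa_k\to\kappa$. Hypothesis \eqref{hyp} holds on $[0,h_k]$. When taking limits, we extend functions by their value at $h_k$.

\emph{Step 2: Limit of the densities.} By Lemma \ref{static}, the functions $u_k(t)$ lie in a compact subset of $W^{1,1}_{\rm loc}$, the fluxes $\kappa_k\nabla u_k+u_kE_k$ are bounded in $L^1_{\rm loc}$, and
\[
E_k-\nabla u_k-D_1[u_k]y\to0\qquad\text{in }L^\infty_tL^1_{\rm loc}.
\]
Also $|D_R[u_k]|\le C_d\tau_k$ for all $R\ge1$, and $\dv E_k=-\LL u_k$. Hence $u_k\to u$ in $C_tW^{1,1}_{\rm loc}$ and $D_1[u_k]\to D$ weakly-$*$, where $(\kappa,D,u)$ is a limit state with $|D|\le2C_d$. With this value of $C_d$ we fix $C_1=2C_d+16d$.

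We next prove that
\begin{equation}\label{ric}
\dot\tau_k\ge c_d\tau_k^2-C(d,N)s_k\qquad\text{on }[0,h_k].
\end{equation}
Drop the index $k$ and let $w=(1-\zeta)u$. We have
\[
\dot\tau=s\int u\,(\kappa\Delta F-E\cdot\nabla F),\qquad E=\nabla Kw-\nabla Kw(0)+K\nabla(\zeta u).
\]
The viscous term is $O(s)$, and so is $s\int\zeta u\,E\cdot\nabla F$. The field $K\nabla(\zeta u)$ is bounded in $L^1(B_4)$ and in $L^\infty(\R^d\setminus B_4)$, while $w|\nabla F|\le C(1+|y|)^{-d-1}$. Its contribution is therefore $O(s)$ too. What remains is $ns$ times the integral in Lemma \ref{mellin}. Since $s\int w|y|^{-n}=\tau+O(s)$, we obtain \eqref{ric}.

We need a second limit when $\rho_k(0)\ge1/3$, because the supremum defining $\rho_k(0)$ may be attained far away. Choose $z_k$ with $u_k(z_k,0)\ge\frac14R_k^\alpha$, where $R_k=1+|z_k|$. Put $u_k^*(y,t)=R_k^{-\alpha}u_k(R_ky,t)$. These functions satisfy \eqref{hyp}, and
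\begin{equation}\label{star}
u_k^*\le N(R_k^{-1}+|y|)^\alpha .
\end{equation}
They solve the equation with viscosity $\kappa_kR_k^{-2}$ and field $R_k^{-1}E_k(R_ky)$. Applying Lemma \ref{static} ii) to $u_k$ at radii $RR_k$, we obtain as before a limit state $(\kappa^*,D^*,u^*)$, where $D^*$ is the limit of $D_{R_k}[u_k]$. Lemma \ref{static} iii), applied to $u_k^*$ with $\delta$ small, gives
\begin{equation}\label{nontriv}
\operatorname*{ess\,sup}_{B_2}u^*(\cdot,0)\ge c_d .
\end{equation}

\emph{Step 3: Limit of the adjoint solutions.} We claim that
\[
\max\{\eta/t_k,\Theta_k(0,1,t)\}\ge c>0\qquad\text{on }[0,h_k]
\]
for large $k$, where $c$ may depend on the sequence. This is clear in alternative (I), and also if $\kappa>0$. Otherwise $\tau_k(0)\ge1/3$ or $\rho_k(0)\ge1/3$. In the first case we use \eqref{ric}. In the second, \eqref{nontriv} and \eqref{hopf} show that $u^*(\cdot,t)\not\equiv0$ for each $t\in[0,h]$, and the claim follows from the convergence of $u_k^*$ in $C_tL^1_{\rm loc}$.

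Since $|x-y|+|z-x|\le Q\,(1+|z|)$, we have $\Theta_k(x,|x-y|,t)\ge c_dQ^{-n}\Theta_k(0,1,t)$. So \eqref{mod} gives
\begin{equation}\label{equi}
|\phi_k(x,t)-\phi_k(y,t)|\le C|x-y|^\gamma Q^{(d+2)\eps}\le CQ^{1/2}.
\end{equation}
Let $\chi\in C_c^\infty$ have zero mean. Then
\begin{multline*}
\frac d{dt}\int\phi_k\chi=-\int\phi_k\,\dv\big(\kappa_k\nabla\chi+\chi E_k+u_k\nabla\chi\big)\\
-\int\phi_k\,\dv\big(u_k\nabla(K\chi-\chi)\big).
\end{multline*}
None of these integrals changes if a function of $t$ is subtracted from $\phi_k$. The first divergence has fixed compact support and is bounded in $L^1$, by Lemma \ref{static}. It converges weakly, as a measure in space and time, to $\Delta(a\chi)+\dv(\chi Dy)$. For the second, we have
\[
|\nabla^j(K\chi-\chi)|\le C_\chi s_k(1+|y|)^{2s_k-d-1-j},\qquad j=1,2 .
\]
This follows from the Fourier transform on bounded sets, and from the kernel and $\int\chi=0$ at infinity. By \eqref{equi} and Lemma \ref{static} i), a dyadic annulus of radius $R$ contributes $O(s_kR^{-1/2})$ to the second integral. That integral is thus $O(s_k)$.

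In particular $\int\phi_k\chi$ is Lipschitz in $t$, uniformly in $k$. Together with \eqref{equi}, this shows that $\phi_k$ minus a fixed smooth spatial average of $\phi_k$ converges locally uniformly. The limit satisfies \eqref{limadj} for $\chi$ of zero mean. Adding a Lipschitz function of $t$, we get a solution $\phi$ of \eqref{limadj} as in Lemma \ref{limit}, with
\begin{equation}\label{one}
\phi(0,0)-\phi(e_1,0)=1 .
\end{equation}
The terms $\kappa r^{-2}$ and $\rho$ in \eqref{mod} give, for $0<t<h$ and every $z$ with $a(z,t)>0$,
\begin{equation}\label{A}
|\phi(x,t)-\phi(y,t)|\le|x-y|^\gamma\Big(\frac{(|x-y|+|z-x|)^2}{a(z,t)}\Big)^{\eps}.
\end{equation}
At time $h$ we obtain
\begin{equation}\label{end}
\frac{|\phi(x,h)-\phi(y,h)|}{|x-y|^\gamma}\le
\begin{cases}
(Q^2/N)^\eps&\text{in case (a)},\\
2^{-\eps}&\text{in case (b)},\\
0&\text{in case (c)},\\
2^{-b}&\text{in case (d)}.
\end{cases}
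\end{equation}
In case (b) we used that $\tau_k(x,r,h_k)\to2$ for fixed $x$ and $r$. Indeed, bounded sets contribute $O(s_k)$, and the kernels for different $(x,r)$ are equivalent at infinity.

\emph{Step 4: Cases (a)--(d).} Let $X$ and $Y$ be the processes of Lemma \ref{limit} starting from $(0,0)$ and $(e_1,0)$, driven by independent Brownian motions. Put $Z=X-Y$ and
\[
\sigma=\inf\big\{t\in[\delta,h):\ a(X_t,t)+a(Y_t,t)\ge16|Z_t|^2\big\},
\]
with $\sigma=h$ if the set is empty. Before $\sigma$ we have $Z\ne0$, and the sum of the two diffusivities is at most $16|Z|^2$. It\^o's formula gives
\begin{equation}\label{mom}
\E|Z_\sigma|^p\le e^{C_1ph}\quad(0<p\le1),\qquad\E\,Q(X_\sigma,Y_\sigma)^2\le C_de^{C_dL}.
\end{equation}
These bounds do not depend on $N$. We choose $N\ge4C_de^{C_dL}$.

If $\sigma<h$, then either $Z_\sigma=0$ or \eqref{A} applies with $z=X_\sigma$ or $z=Y_\sigma$. In both situations,
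\[
|\phi(X_\sigma,\sigma)-\phi(Y_\sigma,\sigma)|\le2^{-\eps}|Z_\sigma|^\gamma .
\]
If $\sigma=h$, we use \eqref{end}. In cases (a)--(c), we combine \eqref{one}, Lemma \ref{limit} ii), and the inequalities of Cauchy--Schwarz and Jensen. As $\delta\to0$,
\[
1-o(1)\le\E\Big[|Z_\sigma|^\gamma\Big(\frac12+\frac{Q(X_\sigma,Y_\sigma)^2}N\Big)^{\eps}\Big]\le e^{C_1\gamma L}\Big(\frac34\Big)^{\eps}.
\]
We choose $\gamma\le\eps$ so small that the right side is less than $1$, which is a contradiction. In case (d) we have $h=\eta$, and the same argument gives
\[
1\le e^{C_1\gamma\eta}\max\{2^{-\eps},2^{-b}\}.
\]
This is false by the choice of $\gamma$ and because $b\log2>C_1\gamma\eta$.

\emph{Step 5: Case (e).} Now $h_k=L$. Since $\tau_k$ does not blow up before time $L$, inequality \eqref{ric} forces
\[
\limsup_k\ \sup_{[0,L/2]}\tau_k\le C_d/L .
\]
Given $L_0$, we can therefore choose $L$ so large that $\tau_k(0)<1/3$ for large $k$, and that on $[0,L_0+1]$
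\[
\|M\|,\ \|M^{-1}\|\le2,\qquad e^{\int_0^tg}\le2(1+t/\eta),\qquad\int_0^t\lambda\ge\frac\eta8\log(1+t/\eta).
\]
The same bounds hold for the starred limit state, when it is defined.

We show that $L_0$ and $c_0\in(0,1/3]$ can be chosen, depending only on $d$ and $\eta$, so that
\begin{equation}\label{flood}
a\ge c_0\qquad\text{on }B_7\times[L_0,L_0+1].
\end{equation}
This is clear if $\kappa\ge1/3$. Otherwise $\rho_k(0)\ge1/3$. Take $L_0$ so that $\eta\log(1+L_0/\eta)$ exceeds a large dimensional constant. Then \eqref{hopf} and \eqref{nontriv} give \eqref{flood} for $a^*=u^*+\kappa^*$. If $R_k\to\infty$, then $a^*\le N|y|^2$ by \eqref{star}, which is impossible. So $R_k\to R\in[1,\infty)$ and $a(y,t)=R^2a^*(y/R,t)$. This proves \eqref{flood}.

Taking $z=0$ in \eqref{A} and using $\gamma\le\eps$, we get
\begin{equation}\label{crude}
|\phi(x,t)-\phi(y,t)|\le(Q^3/c_0)^\eps,\qquad L_0\le t\le L_0+1 .
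\end{equation}
Below, $C_2\ge1$ and $c_2,c_3\in(0,1)$ depend only on $d,\eta,N$. In particular they do not depend on $\eps$ or $\gamma$. For two processes as in Lemma \ref{limit}, started in $B_7\times[0,L_0+1]$, we have $\E\,Q(X_t,Y_t)^3/c_0\le C_2$ for $t\le L_0+1$. Run them up to time $L_0+1$ and use \eqref{crude}. It follows that the oscillation of $\phi$ on $B_7\times[L_0,L_0+1]$ is at most $C_2^\eps$.

On this cylinder, $\phi$ is a strong solution of a uniformly parabolic backward equation with bounded drift. The Krylov--Safonov estimate \cite{KS} yields
\[
\operatorname*{osc}_{B_6}\phi(\cdot,L_0)\le(1-c_2)C_2^\eps .
\]

Return to the processes $X,Y$ of Step 4. Let $\mathcal G$ be the event that both lie in $B_6$ at time $L_0$. The function $\psi=(9-|y|^2)_+^3$ satisfies $\Sigma:\nabla^2\psi\ge-C_d\psi$. Hence $e^{C_dNt}\psi(M^{-1}X_t)$ is a submartingale for a suitable $C_d$, and the same holds for $Y$. By independence, $\mathbb P(\mathcal G)\ge c_3$. On the complement of $\mathcal G$ we use \eqref{crude}, whose right side is at least $1$. We obtain
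\begin{align*}
1-o(1)&\le\E\,|\phi(X_{L_0},L_0)-\phi(Y_{L_0},L_0)|\\
&\le C_2^\eps-\mathbb P(\mathcal G)+(1-c_2)C_2^\eps\,\mathbb P(\mathcal G)\\
&\le1-c_2c_3+2(C_2^\eps-1).
\end{align*}
We choose $\eps$ so small that the last expression is less than $1$. This contradiction ends the proof.
\end{proof}

\section{Uniqueness, inviscid limit and asymptotic behavior}

We fix $\eta=1/(4C_1(d+2))$ in Proposition \ref{dual}, so that $nb\le\gamma/2$. We let $s_0(d)$ be the corresponding $s_1$, decreased if necessary so that Lemma \ref{mellin} applies. In this section $s\le s_0(d)$, and $C_T$ denotes constants depending only on $d$ and $T$. The mass preserving scaling
\begin{equation}\label{mass}
u\to R^du(Rx,R^nt),\qquad\kappa\to R^{n-2}\kappa
\end{equation}
allows us to assume $\kappa\le1$. We write $f^\delta=j_\delta*f$, where $j_\delta$ is a standard mollifier supported in $B_\delta$.

\subsection{Weak solutions}

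We first restate the adjoint estimate as a bound for the linearized flow.

\begin{lem}\label{lin}
Let $\nu$ be a probability measure, let $\delta,\kappa\in(0,1]$, and let $0\le t\le T$. For all $q\in H^\infty\cap L^1$,
\[
\|dS_t^\kappa(\nu^\delta)q\|_{BL}\le C_T\,\delta^{-\gamma/2}\|q\|_{-\gamma},
\]
where the left side is computed with test functions in $C_c^\infty$.
\end{lem}

\begin{proof}
We have $\LL\nu^\delta\le C_d\delta^{-n}$. Place the datum $\nu^\delta$ at time $t_0=c_d\delta^n\le1$. By Proposition \ref{ab}, the solution satisfies $\LL u(t')\le1/t'$ for $t'\ge t_0$. Hence, for all $h>0$,
\[
u(t')\le e^{-h\LL}u(t')+h/t'\le C_dh^{-d/\alpha}+h/t',
\]
so that $\|u(t')\|_\infty\le C_dt'^{-d/n}$. At the terminal time $t'=t_0+t$ we thus have $t'\Theta\le C_T(1+r^{-2})$.

If $\phi(t')\in C_c^\infty$ is bounded by $1$ and $1$-Lipschitz, it follows that $[\phi]_{t'}\le C_T$. By Proposition \ref{dual}, the $C^\gamma$ seminorm of $\phi(t_0)$ is at most $C_Tt_0^{-b}\le C_T\delta^{-\gamma/2}$. The duality formula of Lemma \ref{smooth} concludes the proof.
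\end{proof}

Mollification produces an error of order $\delta^\gamma$, which outweighs the loss $\delta^{-\gamma/2}$. This lets us compare arbitrary weak solutions.

\begin{proposition}\label{comp}
Let $u,\tilde u$ be weak solutions with viscosities $\kappa,\tilde\kappa\in[0,1]$. For $0<t_1<t_2\le T$ and $0<\delta\le1$,
\begin{multline*}
\|u(t_2)-\tilde u(t_2)\|_{BL}\le C_T\,\delta^{\gamma/2}\Big[1+\Big(\frac{W_1(u(t_1),\tilde u(t_1))}\delta\Big)^\gamma\\
+\frac{|\kappa-\tilde\kappa|}{\delta^2}+\int_{t_1}^{t_2}\big(I(u)+I(\tilde u)\big)dt\Big].
\end{multline*}
\end{proposition}

\begin{proof}
Let $\kappa'\in(0,1]$, $S=S^{\kappa'}$ and $V=\nabla Ku$. Since $uV\in L^1(\R^d\times(t_1,t_2))$, the curve $u^\delta$ is absolutely continuous in every $H^k$. It solves \eqref{eq} with viscosity $\kappa'$ and with the source
\[
q=\dv\mathcal R+(\kappa-\kappa')\Delta u^\delta,\qquad\mathcal R=(uV)^\delta-u^\delta V^\delta .
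\]
As in \cite{CET}, we write
\[
\mathcal R(x)=\frac12\iint j_\delta(x-y)j_\delta(x-z)\,(u(y)-u(z))(V(y)-V(z))\,dy\,dz .
\]
Since $\|V\|_{\dot H^s}=\|u\|_{\dot H^{1-s}}$, this gives
\[
\|\mathcal R\|_1+\delta\|\nabla\mathcal R\|_1\le C_d\,\delta^{1-s}\delta^{s}I(u)=C_d\,\delta I(u).
\]
Splitting a test function as $\phi=(\phi-\phi^\delta)+\phi^\delta$, we deduce
\[
\|q\|_{-\gamma}\le C_d\,\delta^\gamma\big(I(u)+\delta^{-2}|\kappa-\kappa'|\big).
\]
Differentiating $t\mapsto S_{t_2-t}u^\delta(t)$ gives the error formula
\[
u^\delta(t_2)-S_{t_2-t_1}u^\delta(t_1)=\int_{t_1}^{t_2}dS_{t_2-t}(u^\delta(t))\,q(t)\,dt .
\]
By Lemma \ref{lin}, the $BL$ norm of the left side is at most
\[
C_T\,\delta^{\gamma/2}\Big(\int_{t_1}^{t_2}I(u)\,dt+\delta^{-2}|\kappa-\kappa'|\Big).
\]
The analogous bound holds for $\tilde u$. Lemma \ref{lin}, applied along the segment from $u^\delta(t_1)$ to $\tilde u^\delta(t_1)$, also gives
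\[
\|S_{t_2-t_1}u^\delta(t_1)-S_{t_2-t_1}\tilde u^\delta(t_1)\|_{BL}\le C_T\,\delta^{-\gamma/2}W_1(u(t_1),\tilde u(t_1))^\gamma .
\]
Finally, $\|u-u^\delta\|_{BL}\le\delta$, and likewise for $\tilde u$. We add these bounds and let $\kappa'\to\kappa$.
\end{proof}

\begin{thm}\label{main}
For each $d\ge2$ there are $s_0(d)>0$ and $\theta(d)>0$ such that the following hold for $0<s\le s_0(d)$, $\kappa\in[0,1]$ and every probability measure $\mu$ on $\R^d$.
\begin{enumerate}
\item \textbf{(Existence and uniqueness)} Problem \eqref{eq} has exactly one weak solution $u$. It satisfies $\LL u(t)\le d/(nt)$ and $I(u(t))\le1/t$ for all $t>0$.
\item \textbf{(Stability and inviscid limit)} If $\tilde u$ is the solution with datum $\tilde\mu$ and viscosity $\tilde\kappa\in[0,1]$, then for $0<t\le T$,
\[
\|u(t)-\tilde u(t)\|_{BL}+\sqrt t\,\|u(t)-\tilde u(t)\|_{L^2}\le C_T\big(W_1(\mu,\tilde\mu)+|\kappa-\tilde\kappa|\big)^{\theta}.
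\]
\item \textbf{(Continuous semigroup)} If $\mu_j\to\mu$ narrowly and $\kappa_j\to\kappa$, the corresponding solutions satisfy $u_j(t)\to u(t)$ in $L^1\cap L^2$ for every $t>0$.
\item \textbf{(Asymptotic behavior)} Let $\kappa=0$. The function $\mathcal B$ in \eqref{bar}, normalized to have unit mass, is the only weak solution with datum $\delta_0$, and $\|u(t)-\mathcal B(t)\|_{L^1}\to0$ as $t\to\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with continuity in time. A probability density has $|\hat u|\le1$. Splitting frequencies at $I(u)^{1/n}$, we get
\begin{equation}\label{nash}
\|u\|^2_{\dot H^\sigma}\le C_dI(u)^{(d+2\sigma)/n},\qquad0\le\sigma\le1-s .
\end{equation}
The choices $\sigma=0$ and $\sigma=1-2s$ give $\|u\nabla Ku\|_1\le C_dI(u)^{1-1/n}$. By Duhamel's formula and narrow continuity, every weak solution satisfies, for $0\le t'<t$,
\begin{equation}\label{time}
W_1(u(t),u(t'))\le C_d\int_{t'}^tI(u)^{1-1/n}+\sqrt{2d\kappa(t-t')}.
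\end{equation}
Call a weak solution \emph{regular} if $I(u(t))\le1/t$ for all $t>0$. Regular solutions satisfy $W_1(u(t),u(t'))\le C_T|t-t'|^{1/n}$ on $[0,T]$.

\emph{Compactness and existence.} Consider regular solutions $u_j$ whose data converge narrowly and whose viscosities converge. They are equicontinuous in $W_1$, hence tight on bounded time intervals. A subsequence converges narrowly at every time. The bounds in $H^{1-s}$, together with tightness, turn this into convergence in $L^1\cap L^2$ for $t>0$. The fields $\nabla Ku_j(t)$ converge weakly in $L^2$. So the limit is a regular solution.

We apply this to $u_j(t)=S_t^{\kappa_j}\mu^{1/j}$, with $\kappa_j\in(0,1]$ and $\kappa_j\to\kappa$. These solutions are regular, since Proposition \ref{ab} gives $I(u_j)=\int u_j\LL u_j\le d/(nt)$. We obtain a regular solution with datum $\mu$, and it satisfies $\LL u\le d/(nt)$.

\emph{Stability of regular solutions.} Let $u,\tilde u$ be regular, and suppose that
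\[
W_1(\mu,\tilde\mu)+|\kappa-\tilde\kappa|^{1/2}\le\delta\le1 .
\]
For $t\le\delta^n$ we have $W_1(u(t),\tilde u(t))\le C_T\delta$. For larger $t$ we apply Proposition \ref{comp} with $t_1=\delta^n$. In both cases
\begin{equation}\label{final}
\|u(t)-\tilde u(t)\|_{BL}\le C_T\,\delta^{\gamma/2}(1+|\log\delta|).
\end{equation}
Mollifying at a scale $r\le1$, we also have
\[
\|u(t)-\tilde u(t)\|_{L^2}\le C_dr^{-1-d/2}\|u(t)-\tilde u(t)\|_{BL}+C_dr^{1-s}t^{-1/2}.
\]
Optimizing in $r$ proves (2) for regular solutions. When no admissible $\delta$ exists, (2) follows from \eqref{nash}. In particular, regular solutions are unique.

\emph{Every weak solution is regular.} Let $u$ be a weak solution and let $t_*>0$. Compare $u(t_*+\cdot)$ with the regular solution $\tilde u$ that has datum $u(t_*)$ and the same viscosity. The function $I(u(t_*+\cdot))$ is integrable on $(0,T)$. By \eqref{time} and H\"older's inequality,
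\[
W_1(u(t_*+t),\tilde u(t))\le Ct^{1/n},
\]
where $C$ depends on $u$, $t_*$ and $T$. Proposition \ref{comp} with $t_1=\delta^n$ gives \eqref{final} for this pair, with a constant independent of $\delta$. Letting $\delta\to0$, we find $u(t_*+\cdot)=\tilde u$. Hence $I(u(t))\le1/(t-t_*)$, and we let $t_*\to0$. This proves (1) and (2).

Assertion (3) follows from compactness and uniqueness. For (4), note that $\mathcal B$ is a weak solution with datum $\delta_0$. The rescaled solutions \eqref{mass} have data converging narrowly to $\delta_0$ as $R\to\infty$. By (3), they converge to $\mathcal B(1)$ in $L^1$ at time $1$, which is the assertion.
\end{proof}

\begin{remark}
The bound $\LL u\le d/(nt)$ is a conclusion of Theorem \ref{main} and is not part of Definition \ref{weak}. It holds with equality on the positivity set of $\mathcal B$.
\end{remark}

\subsection{Minimizing movements}

On the line, the solutions of \cite{CFP} are limits of the variational scheme of Jordan, Kinderlehrer and Otto \cite{JKO}. We can now say the same in any dimension. Let $\mu\in\dot H^{-s}$ be a probability measure with finite second moment. Given a step $h>0$, let $u_h^0$ be the Gaussian regularization of $\mu$ used in \cite{LMS}, and define
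\[
u_h^k=\operatorname*{argmin}_{\nu\in\mathcal P_2(\R^d)}\Big\{\frac12\|\nu\|^2_{\dot H^{-s}}+\frac1{2h}W_2^2(\nu,u_h^{k-1})\Big\}.
\]
Let $u_h(t)$ be the piecewise constant interpolation.

\begin{thm}\textbf{(Convergence of the scheme)}
If $0<s\le s_0(d)$, then for every $t\ge0$ the whole family $u_h(t)$ converges narrowly, as $h\to0$, to the solution $u(t)$ of Theorem \ref{main} with $\kappa=0$.
\end{thm}

\begin{proof}
By \cite[Theorem 1.1]{LMS}, every sequence $h_j\to0$ has a subsequence along which $u_{h_j}(t)$ converges narrowly for all $t$. The limit is an absolutely continuous curve in $(\mathcal P_2,W_2)$ that starts from $\mu$, lies in $L^2_{\rm loc}((0,\infty);H^{1-s})$, and solves the equation in distributions. It is a weak solution in the sense of Definition \ref{weak}, so it equals $u$.
\end{proof}

\begin{remark}
The smallness of $s$ enters in two places: the sign of the multiplier in Lemma \ref{mellin}, and the approximation by a local equation in Proposition \ref{dual}. We do not know whether weak solutions are unique for $s_0(d)<s<1$.
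\end{remark}

\end{document}
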